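\documentclass{article}
\usepackage{latexsym,amssymb,amsmath}

\newcommand\beginpf{\noindent \emph{Proof: }}
\newcommand\eprf{\hfill$\Box$\medskip}
\newcommand\remark{\noindent \emph{Remark: }}
\newcommand\scrP{{\cal P}}
\newcommand\scrL{{\cal L}}
\newcommand\ol{\overline}
\newcommand\dist{\mathrm{dist}}
\newcommand\HD{\mathrm{HD}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{H\"older potentials and phase transitions\\ for mixing quadratic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a real quadratic map which is topologically mixing on its core, every potential of H\"older exponent greater than $1/2$ has a unique equilibrium state and real-analytic pressure. The exponent is sharp. There is a mixing quadratic map with a phase transition for a potential of exponent $1/2$, both on the interval and on the Julia set. The same map admits a H\"older potential with two equilibrium states.
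\end{abstract}

\section*{Introduction}

This note answers a basic question in one-dimensional thermodynamic formalism: can a mixing quadratic map have a phase transition for a H\"older continuous potential? It can, and the H\"older exponents for which this happens are exactly those in $(0,1/2]$.

In Proposition \ref{prop:freeze} we construct a mixing quadratic map and a $1/2$-H\"older potential whose pressure function is not analytic. In Proposition \ref{prop:two} we show that the same map has a H\"older potential with two equilibrium states. In Proposition \ref{prop:above} we show that neither phenomenon occurs, for any mixing quadratic map, once the exponent exceeds $1/2$. Proposition \ref{prop:feig} gives a phase transition on the Julia set of the Feigenbaum polynomial.

For maps with critical points, the classical theory requires the potential to be small compared with its pressure (\cite{HK}, \cite{DU}, \cite{BT}). Inoquio-Renteria and Rivera-Letelier \cite{IRL} and Li and Rivera-Letelier \cite{LRL1} removed this requirement by imposing one on the map instead. For interval maps, \cite{LRL1} asks that the derivatives along the critical orbits tend to infinity, and it is the closest earlier work. Buzzi \cite{Buzzi} treats potentials which are regular with respect to the symbolic coding. As far as we know, it has remained open whether a mixing quadratic map needs any further hypothesis.

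Earlier examples of phase transitions have other causes: a neutral cycle (see \cite{CM} for a recent account), a failure of transitivity (\cite{Dobbs}, \cite{ABR}), or a potential which is not H\"older (\cite{Hofbauer}, \cite{BK}, \cite{BL}).

We write $f(x)=x^2+c$ with $c\in[-2,-1)$. Let $I=[c,f(c)]$ be the core, $J$ the Julia set and $q<0$ the orientation-reversing fixed point. We call $f$ \emph{mixing} if it is topologically mixing on $I$. This happens exactly when $f$ is not renormalisable. Every subinterval of $I$ then eventually covers $I$, all periodic points are repelling, and $I\subset J$. For this and other background see \cite{dMvS}.

The entropy of an invariant probability measure $\nu$ is denoted by $h_\nu$, and its Lyapunov exponent by $\chi_\nu=\int\log|Df|\,d\nu$. The \emph{pressure} of a continuous potential $\varphi$ is
$$
\scrP(\varphi):=\sup_\nu\Big(h_\nu+\int\varphi\,d\nu\Big),
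$$
the supremum being over invariant probability measures on $I$. We write $\scrP_J(\varphi)$ for the supremum over those on $J$. A measure attaining the supremum is an \emph{equilibrium state}. A \emph{phase transition} is a point where $t\mapsto\scrP(t\varphi)$ is not real-analytic. The potential is \emph{hyperbolic} if $\scrP(\varphi)>\sup_\nu\int\varphi\,d\nu$. We put $S_n\varphi=\sum_{i<n}\varphi\circ f^i$, and $[\varphi]_\alpha$ is the $\alpha$-H\"older seminorm.

An interval $U=(-r,r)$ is \emph{nice} if $f^j(r)\notin U$ for all $j\geq1$. The real points whose orbits meet $U$ form disjoint open intervals, the \emph{landing domains}, of which $U$ is one. On a landing domain $W$ the first time $\tau(W)\geq0$ spent in $U$ is constant, and the \emph{landing map} $f^{\tau(W)}:W\to U$ is a diffeomorphism. The \emph{chain} of $W$ is the sequence of landing domains $W,f(W),\ldots,U$. The components of the domain of the first return map to $U$ are the \emph{return domains}. The one containing $0$ is \emph{central}. The others come in pairs $\pm W$, and each is mapped diffeomorphically onto $U$.

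The \emph{principal nest} is defined by $I^0=(q,-q)$, with $I^{j+1}$ the central return domain of $I^j$. The level $m$ is \emph{non-central} if the first return of $0$ to $I^{m-1}$ falls outside $I^m$. If $f$ is mixing and $0$ is recurrent, the nest shrinks to $0$ and has infinitely many non-central levels $m_1<m_2<\cdots$. Conversely, if $f^2(0)>-q$ and there are infinitely many non-central levels, then $f$ is mixing and $0$ is recurrent (see \cite{Lyubich}).

We use the Koebe principle freely, as well as Ma\~n\'e's theorem \cite{Mane} that, when all cycles are repelling, orbits avoiding a neighbourhood of $0$ are uniformly expanded. We also need the following results.
\begin{itemize}
\item[(A)] If $f$ is mixing and $\varphi$ is H\"older and hyperbolic, then $\varphi$ has a unique equilibrium state. It has positive entropy and is exponentially mixing, and $t\mapsto\scrP(t\varphi)$ is real-analytic near $t=1$ \cite{LRL2}.
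\item[(B)] If $f$ is mixing and $|Df^n(c)|\to\infty$, then every H\"older potential is hyperbolic \cite{LRL1}.
\item[(C)] If $f$ is mixing and $0$ is recurrent, then $|I^{m_k+1}|/|I^{m_k}|\to0$ (\cite{Lyubich}, \cite{Shen}).
\item[(D)] Every invariant probability measure on $J$ has $\chi_\nu\geq0$ \cite{Przytycki}. It satisfies $h_\nu\leq2\chi_\nu$, and $h_\nu\leq\chi_\nu$ if it is carried by $I$ \cite{Ruelle}.
\end{itemize}

Our starting point is an idea of Dobbs \cite{Dobbs}. A restrictive interval splits a unimodal map into two parts which can be adjusted almost independently. Along a tower of such intervals, periods can be made to grow as fast as one likes while derivatives stay under control. The tower ends in a measure of zero exponent, which is an equilibrium state of $-t\log|Df|$ for all $t\geq1$.

A mixing map has no restrictive interval, but it can have almost restrictive ones, as in Johnson's example \cite{Johnson}. At the $n$th level the critical orbit then spends $T_n$ returns in a saddle-node bottleneck before escaping. The independence survives: the geometry of the next level is bounded in terms of that of level $n$, whatever the value of $T_n$.

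It remains to replace $\log|Df|$ by a H\"older function. Truncation will not do, since a measure of zero exponent on $I$ has $0$ in its support. We cut the singularity into pieces, one for each level, and spread each piece backwards along chains. Spreading over intervals $W_k$ divides the $\alpha$-H\"older norm by a multiple of $\sum|W_k|^\alpha$. In a bottleneck $|W_k|$ behaves like $k^{-2}$, so this sum can be made large exactly when $\alpha\leq1/2$. When $\alpha>1/2$ all such sums are small, and a horseshoe at each level rules out a phase transition.

\section*{Results}

We begin with the exponents above $1/2$, for which we need a lower bound on the pressure. Throughout, $C$ denotes a constant which may change from line to line but does not depend on the level.

\begin{lem}\label{lem:horseshoe}
Let $Y_1,\ldots,Y_p$ be disjoint compact subintervals of an interval $Y\subset I$. Suppose that $f^{t_i}(Y_i)\supset Y$ with $t_i\geq1$, and that $S_{t_i}\varphi\geq b_i$ on $Y_i$. If $\sum e^{b_i}>1$, then $\scrP(\varphi)>0$.
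\end{lem}
\beginpf
Choose $s>0$ with $\sum e^{b_i-st_i}=1$. Every word $w=i_1\ldots i_n$ is followed by some orbit, which has Birkhoff sum at least $b(w)=\sum b_{i_l}$ at time $t(w)=\sum t_{i_l}$. Distinct words with the same time $t$ give $(t,\varepsilon)$-separated points, where $\varepsilon$ is less than the gaps between the $Y_i$. The series $\sum_we^{b(w)-st(w)}$ diverges, so $\scrP(\varphi)\geq s$.
\eprf

In the next two lemmas $f$ is mixing and $0$ is recurrent. We write $m=m_k$ and $m'=m_{k+1}$. The central branch $G:I^{m+1}\to I^m$ has the form $G=F\circ f$, with $F$ a landing map. For $m\leq i<m'$ put $Z_i=I^i\setminus\ol{I^{i+1}}$. For these $i$ we have $I^{i+1}=G^{-1}(I^i)$. Hence, if $m<i<m'$, then $G$ maps each component of $Z_i$ diffeomorphically onto a component of $Z_{i-1}$.

\begin{lem}\label{lem:koebe}
For $m<j\leq m'$, every landing map to $I^j$ extends to a diffeomorphism onto $I^m$. The distortion of the landing maps to $I^j$ tends to $1$ uniformly as $j\to\infty$. Moreover $D^2G=2(1+o(1))DF(c)$ uniformly on $I^{m+1}$ as $k\to\infty$.
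\end{lem}
\beginpf
Before landing in $I^{m+1}$, an orbit meets $I^m$ only in non-central return domains, and these are mapped onto $I^m$. This gives the extension for $j=m+1$. It also shows that if the landing domain lies in $Z_m$, then so does the domain of the extension.

By a \emph{block} we mean $G^{i-m}$ on a component of $Z_i$, where $m<i<m'$, followed by a landing map from $Z_m$ to $I^{m+1}$. A block extends to a diffeomorphism from a subinterval of that component onto $I^m$. A landing map to $I^j$ is a restriction of a landing map to $I^{m+1}$ followed by blocks, so it extends too.

The distortion statement now follows from (C) and the Koebe principle. The same argument, one non-central level earlier, shows that $|D^2F/DF|$ times the length of the domain of $F$ tends to $0$. That length is at least $x^2$ for $x\in I^{m+1}$, and $D^2G(x)=2DF(fx)+4x^2D^2F(fx)$.
\eprf

Let $E(j)$ be the supremum of $\sum_{i=0}^{\tau(W)}|f^i(W)|^\alpha$ over the landing domains $W$ of $I^j$. It is finite by Ma\~n\'e's theorem.

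\begin{lem}\label{lem:sums}
If $\alpha>1/2$, then $E(j)\to0$ as $j\to\infty$.
\end{lem}
\beginpf
Let $k$ be large and put $\varepsilon=|I^{m+1}|/|I^m|$. Take $j'>j\geq m$ and a chain $(Y_i)$ ending at $I^{j'}$. Cut it after each visit to $I^j$. Each piece lies inside a chain of $I^j$, along which the distortion is at most $3/2$. Therefore
\begin{equation}\label{eqn:transfer}
\sum_i|Y_i|^\alpha\leq\frac32\,E(j)\sum_{Y_i\subset I^j}\big(|Y_i|/|I^j|\big)^\alpha.
\end{equation}

First take $j=m$ and $j'=m+1$. Successive visits to $I^m$ are linked by non-central return branches. Rescale $I^m$ to $(-1,1)$. The inverse of such a branch is $\pm\sqrt{B}$, where $B:(-1,1)\to(0,1)$ is monotone with distortion at most $3/2$. Thus $B(y)(1-B(y))\geq\frac49\,DB(y)^2(1-y^2)$. It follows that $\pm\sqrt B$ contracts the metric $|dy|/\sqrt{1-y^2}$ by a factor $3/4$. This metric dominates the Euclidean one, and $I^{m+1}$ has length $O(\varepsilon)$ in it. So (\ref{eqn:transfer}) gives
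\begin{equation}\label{eqn:gain}
E(m+1)\leq C\varepsilon^\alpha E(m).
\end{equation}

Now suppose $m'\geq m+2$. We claim that
\begin{equation}\label{eqn:annuli}
\sum_{m<i<m'}|Z_i|^\alpha\leq C|I^{m+1}|^\alpha.
\end{equation}
Write $I^i=(-x_i,x_i)$, and choose the orientation so that $G(x_{i+1})=x_i$. With $\Delta(x)=G(x)-x$ we have $|Z_i|=2\Delta(x_{i+1})$. Since $G(0)\in I^{m+1}$, we have $G(x_{m+1})-G(0)\geq x_{m+1}$. Lemma \ref{lem:koebe} then gives $D^2\Delta\geq1/x_{m+1}$. So the set $\{0<\Delta\leq s\}$ consists of at most two intervals, each of length at most $\sqrt{2sx_{m+1}}$. The points $x_{i+1}$ at which $s/2<\Delta\leq s$ are $s/2$-separated. For $s\leq x_{m+1}$ there are thus at most $C\sqrt{x_{m+1}/s}$ of them. Summing over dyadic $s$ and using $\alpha>1/2$ gives (\ref{eqn:annuli}).

Take $j=m+1$ and $m+2\leq j'\leq m'$. Group the visits of the chain to $I^{m+1}$, other than the last, into blocks. Suppose a block ends by landing on $Y'\subset I^{m+1}$. By the extension property and the Koebe principle, its interval in $Z_i$ has length at most $C|Z_i||Y'|/|I^m|$. By (\ref{eqn:annuli}), the block contributes at most $C\varepsilon^\alpha(|Y'|/|I^{m+1}|)^\alpha$ to the right-hand sum in (\ref{eqn:transfer}). The first interval of a block is the $Y'$ of the preceding block, so that sum is at most $\sum_{l\geq0}(C\varepsilon^\alpha)^l\leq2$. Hence $E(j')\leq3E(m+1)$.

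With (\ref{eqn:gain}) and (C), this gives $E(j)\leq E(m_k)/2$ for all large $k$ and all $m_k<j\leq m_{k+1}$.
\eprf

\begin{prop}\label{prop:above}
Let $f$ be mixing and let $\varphi:I\to\mathbb R$ be $\alpha$-H\"older with $\alpha>1/2$. Then $\varphi$ is hyperbolic. It has a unique equilibrium state, which has positive entropy and is exponentially mixing, and $t\mapsto\scrP(t\varphi)$ is real-analytic on $\mathbb R$.
\end{prop}
\beginpf
By (A), applied to each $t\varphi$, it suffices to prove hyperbolicity. If $0$ is not recurrent, this follows from (B) and Ma\~n\'e's theorem. So let $0$ be recurrent, and suppose that $\varphi$ is not hyperbolic. After subtracting a constant, there is an ergodic measure $\mu$ with $\int\varphi\,d\mu=\scrP(\varphi)=0$. Let $K$ be its support.

Suppose $0\in K$. Let $W$ be a return domain of $I^j$, with return time $\tau$. For large $j$, Lemma \ref{lem:sums} shows that $S_\tau\varphi$ varies by at most $2[\varphi]_\alpha E(j)<1/10$ on $W\cup-W$. If $W$ is not central, apply Lemma \ref{lem:horseshoe} to the closures of $W$ and $-W$. It gives
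$$
S_\tau\varphi\leq-\log2+1/10<-1/2\quad\text{on }W.
$$
Let $s_j$ be the Birkhoff sum of $0$ up to its first return to $I^j$. If level $j+1$ is central, then $s_{j+1}=s_j$. Otherwise the first return to $I^{j+1}$ consists of the central return to $I^j$ followed by at least one non-central return, so $s_{j+1}\leq s_j-1/2$. Thus $s_j\to-\infty$. For large $j$ we therefore have $S_\tau\varphi<-1/2$ on the central domain as well. Since $\mu(I^j)>0$, Kac's formula gives $\int\varphi\,d\mu=\int_{I^j}S_\tau\varphi\,d\mu<0$, a contradiction.

Suppose $0\notin K$. Then $K$ is hyperbolic, and it misses $\partial I$ because $0$ is recurrent. Fix $U=I^j$ with $\ol U\cap K=\emptyset$. For small $\delta$, balls of radius $\delta$ centred on $K$ pull back diffeomorphically along orbits in $K$, shrinking exponentially and staying in $I\setminus\ol U$. The landing domains of $U$ are dense in $I$ and their closures miss $K$. So each such ball contains one from a fixed finite family.

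For every $n$ there is $x\in K$ with $S_n\varphi(x)\geq0$. Pulling back along its orbit gives a landing domain $W_n\subset I$ with landing time at least $n$, on which the Birkhoff sum up to landing is at least $-C$. Infinitely many of the $W_n$ have pairwise disjoint closures. Fix $N$ with $f^N(\ol U)=I$, and choose intervals in $\ol U$ which $f^N$ maps onto these closures. Lemma \ref{lem:horseshoe}, applied to sufficiently many of them, gives $\scrP(\varphi)>0$, again a contradiction.
\eprf

We turn to the construction of phase transitions. In the next lemma $f$ need not be mixing. Assume that $0$ is recurrent and that $A:=\omega(0)$ lies in $J$. Let $U_n=(-r_n,r_n)$, $n\geq n_0$, be nice intervals with $r_n$ decreasing to $0$. For a landing domain $W$ of $U_n$, let $\Lambda(W)$ be the modulus of the derivative of the landing map at the preimage of $0$. Put
$$
\sigma(W):=\sum_{i=0}^{\tau(W)}\Lambda(f^i(W))^{-\alpha},
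$$
and let $K_n$ be the infimum of $\sigma(W)$ over the landing domains of $U_n$ which meet $f(A\cap U_n)$.

\begin{lem}\label{lem:spread}
Let $0<\alpha\leq1$, and suppose $\sum_n r_{n+1}^{-\alpha}/K_n<\infty$. Then there is an $\alpha$-H\"older function $\psi:J\to\mathbb R$ such that $\int\psi\,d\nu\geq\chi_\nu$ for every invariant probability measure $\nu$ on $J$, with equality whenever $\nu(A)=1$.
\end{lem}
\beginpf
For $z\in\mathbb C$ put
$$
\ell_n(z)=\log\max(|2z|,r_{n+1})-\log\max(|2z|,r_n).
$$
Then $\ell_n\leq0$, it vanishes for $|z|\geq r_n/2$, and $[\ell_n]_\alpha\leq Cr_{n+1}^{-\alpha}$. Moreover
$$
\log|Df(z)|=\log\max(|2z|,r_{n_0})+\sum_{n\geq n_0}\ell_n(z).
$$

Fix $n$. For an interval $Y$, let $D(Y)$ be the open disc with diameter $Y$. The inverse of a landing map $W\to U_n$ extends univalently to $D(U_n)$, and its image $\hat W$ lies in $D(W)$ by the Schwarz lemma (\cite{dMvS}, Section VI.5). So the sets $\hat W$ are pairwise disjoint. Define $\ell_W=\ell_n\circ f^{\tau(W)}$ on $\hat W$, and $\ell_W=0$ elsewhere. The Koebe theorem, applied on the disc of radius $3r_n/4$, gives
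$$
[\ell_W]_\alpha\leq C\Lambda(W)^\alpha r_{n+1}^{-\alpha}.
$$

Put $\theta(W)=\min(\sigma(W)/K_n,1)$. Define weights by $w(U_n)=\theta(U_n)$, and $w(W)=\theta(W)-\theta(f(W))$ for $W\neq U_n$. Then $0\leq w(W)\leq\Lambda(W)^{-\alpha}/K_n$. As the supports are disjoint, the function $\tilde\ell_n=\sum_Ww(W)\ell_W$ satisfies $[\tilde\ell_n]_\alpha\leq Cr_{n+1}^{-\alpha}/K_n$. All the $\tilde\ell_n$ vanish for $|z|\geq2$. Hence
$$
\psi(z):=\log\max(|2z|,r_{n_0})+\sum_{n\geq n_0}\tilde\ell_n(z)
$$
is $\alpha$-H\"older on $J$.

Let $\hat\nu$ be the natural extension of $\nu$ to backward orbits $(z_{-i})_{i\geq0}$. By invariance,
$$
\int\tilde\ell_n\,d\nu=\int\ell_n(z_0)\sum_{W:\ z_{-\tau(W)}\in\hat W}w(W)\ d\hat\nu.
$$
The domains in the inner sum have distinct landing times, and with each $W\neq U_n$ they include $f(W)$. So the sum telescopes to the supremum of $\theta$ over these domains, which is at most $1$. Since $\ell_n\leq0$, we get $\int\tilde\ell_n\,d\nu\geq\int\ell_n\,d\nu$.

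Suppose $\nu(A)=1$. Almost every backward orbit with $z_0\in U_n$ has a least $p\geq1$ with $z_{-p}\in A\cap U_n$. The landing domain containing $z_{-p+1}$ occurs in the inner sum and has $\theta=1$. So equality holds. Summing over $n$ completes the proof.
\eprf

\remark Suppose in addition that $A$ carries an invariant measure $\mu$ with $\chi_\mu=0$. By (D) we have $h_\mu=0$, and $h_\nu-t\int\psi\,d\nu\leq0$ for every $\nu$ on $J$ and every $t\geq2$. Thus $\scrP_J(-t\psi)=0$ for $t\geq2$, and $\mu$ is an equilibrium state. If $I\subset J$, the same holds for $\scrP(-t\psi)$ when $t\geq1$.

\smallskip

We now build the tower of almost restrictive intervals. Given integers $T_n\geq2$, $n\geq0$, put $U_n=I^{T_0+\cdots+T_{n-1}}$, so that $U_0=I^0$. Let $G_n:U_n'\to U_n$ be the central return branch.

\begin{lem}\label{lem:tower}
For every such sequence there is a mixing map $f$, with recurrent critical point, whose non-central levels are those of $U_1,U_2,\ldots$, and which has the following properties.
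\begin{itemize}
\item $G_n$ has no fixed point, and $G_n^{T_n}$ maps $U_{n+1}$ into $U_n$, boundary to boundary.
\item There are non-central return domains $\pm W_n$ of $U_n$, with return map $H_n$, such that
$$
G_{n+1}=H_n\circ G_n^{T_n}\ \text{ on }U_{n+1}',\qquad H_{n+1}=H_n^2\circ G_n^{T_n}\ \text{ on }\pm W_{n+1}.
$$
\end{itemize}
\end{lem}
\beginpf
We construct open parameter intervals $\Omega_n$ with $\ol{\Omega_{n+1}}\subset\Omega_n$. On $\Omega_n$ the return times of $G_n$ and $H_n$ are constant. The intervals $U_n$ and $W_n$ vary continuously on $\ol{\Omega_n}$. As $c$ crosses $\Omega_n$, the point $G_n(0)$ crosses $U_n$ from end to end.

We have $f^3(0)>-q$ at $c=-2$, and $f^3(0)<q$ at $c=-6/5$. Between these parameters choose $\Omega_0$ on which $f^3(0)$ crosses $U_0$. There $f^2(0)>-q$, so $G_0=f^3$, and there are return domains $\pm W_0$ with $H_0=f^2$.

Given $\Omega_n$, drop the index $n$ and write $U=(-x_0,x_0)$ and $U'=(-x_1,x_1)$. Choose the orientation so that $G(x_1)=x_0$, and let $W$ be the positive one of the two domains. On some closed subinterval of $\Omega_n$, the point $G(0)$ moves within $[0,x_0)$ from the midpoint of $W$ to $0$. Extend $G|_{[0,x_1]}$ by the constant $x_0$ on $[x_1,x_0]$, and let $e$ be the $T$th iterate of $0$ under the extension. Then $e$ is continuous in $c$ and moves from $x_0$ to $0$. So on a smaller interval it crosses $W$.

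While $e\in W$, the orbit of $0$ under $G$ increases past $x_1$, so $G$ has no fixed point. Let $x_{i+1}$ be the positive preimage of $x_i$. Then $G(0)\in(x_T,x_{T-1})$. Hence $U_{n+1}=(-x_T,x_T)$, its level is the next non-central one, and $G^T$ maps $[0,x_T]$ homeomorphically onto $[e,x_0]$.

As $e$ crosses $W$, the point $H(e)$ crosses $U$. Let $\Omega_{n+1}$ be a subinterval on which $H(e)$ crosses $U_{n+1}$. There $G_{n+1}=H\circ G^T$. The part of $W$ to the right of $H^{-1}(\ol{U_{n+1}})$ lies in $(e,x_0)$. It is mapped by $H$ onto a component of $U\setminus\ol{U_{n+1}}$, which contains $W$ or $-W$. So it contains an interval which $H^2$ maps onto $U_{n+1}$. The preimages of this interval under $G^T$ are the domains $\pm W_{n+1}$.

Any $c\in\bigcap\Omega_n$ has the required properties.
\eprf

Fix such a map for the sequence $T_0=2$, $T_{n+1}=2^{2^{T_n}}$, and let $A=\omega(0)$. The critical orbit returns to $U_n$ only through the branches $G_n$ and $H_n$, and so at bounded intervals. Hence every point of $A$ enters $\ol{U_1}$, and $q\notin A$. The endpoints of $U_n$, $U_n'$ and $\pm W_n$ are eventually mapped to $q$, so they are not in $A$ either. Thus $A\cap U_n\subset U_n'\cup W_n\cup-W_n$, and every point of $A$ lies on the return path of a point of $A\cap U_n$.

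Write $G_n=F_n\circ f$ and $\kappa_n=|DF_n(c)|$. The geometry of level $n$ is measured by
$$
M_n:=\max\big\{2,\ \kappa_n,\ \sup|DH_n|,\ 1/\dist(A\cap U_n,\partial U_n)\big\}.
$$
Note that $r_n\geq1/M_n$, where $U_n=(-r_n,r_n)$. Part (b) below, in which $T_n$ does not appear, is the independence described in the introduction.

\begin{lem}\label{lem:bounds}
There are constants $C,N\geq1$ such that the following hold for all large $n$ and $j$.
\begin{itemize}
\item[(a)] If $x,G_n(x),\ldots,G_n^{k-1}(x)\in U_n'$, then $|DG_n^k(x)|\leq M_n^Ck^2$.
\item[(b)] $M_{n+1}\leq M_n^C$.
\item[(c)] If $x\in I$ and $\dist(x,A)\leq j^{-N}$, then $\dist(f^j(x),A)\leq1/j$.
\end{itemize}
\end{lem}
\beginpf
Keep the notation and orientation of the previous proof, and put $\gamma=G(0)$ and $\Delta(x)=G(x)-x>0$. For large $n$, Lemma \ref{lem:koebe} gives $\kappa\leq D^2G\leq3\kappa$ on $U'$, and (C) gives $x_1<x_0/2$. Then $\Delta(x_1)>\Delta(0)$ and $D\Delta(0)=-1$, so $\Delta$ has an interior minimum $\bar x>0$. Integrating $2D\Delta\,D^2\Delta$ from $\bar x$ gives $(D\Delta)^2\leq6\kappa\Delta$. Thus $\sqrt\Delta$ is $2\sqrt\kappa$-Lipschitz.

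Let $y_0,\ldots,y_{k-1}\in[0,x_1]$ be an orbit of $G$. Convexity gives $DG(y_i)\leq\Delta(y_{i+1})/\Delta(y_i)$ for $i<k-1$. As $x_0\leq2$, it follows that
\begin{equation}\label{eqn:convex}
DG^k(y_0)\leq6\kappa\,\Delta(y_{k-1})/\Delta(y_0).
\end{equation}
Since $y_{i+1}-y_i=\Delta(y_i)$, the Lipschitz bound gives
$$
\Delta(y_{i+1})^{-1/2}\geq\Delta(y_i)^{-1/2}-2\sqrt\kappa.
$$
Summing, and using $\Delta\leq2$, we obtain $\Delta(y_{k-1})/\Delta(y_0)\leq(1+3k\sqrt\kappa)^2$. This proves (a), $G$ being even.

For (b), note that $DG(\bar x)=1$, so $\bar x\geq1/(3\kappa)$ and $\gamma\geq\kappa\bar x^2/2\geq1/(18\kappa)$. Let $y\in[0,x_T]\subset[0,\gamma]$. Then $\Delta(y)\geq\gamma-y+\kappa y^2/2\geq1/(C\kappa)$, and
$$
\Delta(G(y))\geq\frac\kappa2\big(G(y)^2-y^2\big)\geq\frac{\kappa\gamma}2\,\Delta(y)\geq\frac1{C\kappa}.
$$
By (\ref{eqn:convex}), both $DG^{T-1}(G(y))$ and $DG^T(y)$ are at most $M_n^C$. The formulae of Lemma \ref{lem:tower} now bound $\kappa_{n+1}$ and $\sup|DH_{n+1}|$ by a power of $M_n$. The same holds for $1/\dist(A\cap U_{n+1},\partial U_{n+1})$, because $G^T$ maps $A\cap U_{n+1}$ into $A\cap U_n$ and $\partial U_{n+1}$ into $\partial U_n$.

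For (c), choose $n$ with $T_{n-1}\leq j<T_n$. By (b) we have $M_n\leq\exp(C^n)$, so $M_{n-1},M_n\leq j$. The return times of $G_{n-1}$ and $H_{n-1}$ are at most $3\prod_{i\leq n-2}(T_i+2)\leq\log j$.

An orbit segment of length $j$ in $A$ meets at most two return paths to $U_{n+1}$. Split these at their visits to $U_n$, and split the incomplete parts at the two ends at their visits to $U_{n-1}$. The segment becomes a composition of a bounded number of pieces. Each piece is of one of three kinds, with $i\in\{n-1,n\}$: at most $\log j$ iterates of $f$, or $H_i$, or $G_i^k$ with $k\leq j$.

Each piece is $j^C$-Lipschitz on the ball of radius $j^{-C}$ about its starting point. For the first kind this holds because $|Df|\leq5$ near $I$. For the others, note that $G_i$ and $H_i$ send $A$ into $A$ and boundary to boundary. So the points of $A\cap U_i$ are at distance at least $1/(6M_i^2)$ from the boundaries of $U_i'$ and $\pm W_i$. This settles $H_i$. For $G_i^k$, induction on $k$ using (a) shows that the images of the ball stay in $U_i'$, and (a) gives the Lipschitz bound. Composing the pieces proves (c).
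\eprf

\begin{prop}\label{prop:freeze}
There exist a mixing real quadratic map $f$ and a $1/2$-H\"older function $\psi:J\to\mathbb R$ such that
\begin{itemize}
\item $\scrP(-t\psi)=0$ for all $t\geq1$;
\item $\scrP_J(-t\psi)=0$ for all $t\geq2$.
\end{itemize}
For these $t$, every invariant probability measure on $\omega(0)$ is an equilibrium state, of zero entropy. Both pressure functions are positive at $t=0$, so both have a phase transition.
\end{prop}

\begin{prop}\label{prop:two}
For the same map there is a H\"older potential $\varphi:I\to\mathbb R$ with two ergodic equilibrium states, one of zero and one of positive entropy. The function $t\mapsto\scrP(t\varphi)$ is not differentiable at $t=1$.
\end{prop}

\noindent\emph{Proof of Proposition \ref{prop:freeze}:}
Take the map fixed above, and $\alpha=1/2$. Only two landing domains of $U_{n+1}$ meet $f(A\cap U_{n+1})$, namely those containing $f(U_{n+1}')$ and $f(W_{n+1})$. For each $1\leq k<T_n$, the chain of either one contains a domain whose landing map is $H_n\circ G_n^k$ or $H_n^2\circ G_n^k$. By Lemma \ref{lem:bounds}(a),
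$$
K_{n+1}\geq M_n^{-C}\sum_{1\leq k<T_n}\frac1k\geq M_n^{-C}\log T_n.
$$
By Lemma \ref{lem:bounds}(b),
$$
\frac{r_{n+2}^{-1/2}}{K_{n+1}}\leq\frac{\exp(C^n)}{\log T_n},
$$
which is summable. So Lemma \ref{lem:spread} applies.

Let $\mu$ be an invariant probability measure on $A$. Returns from $A\cap U_n$ to $U_n$ take at least $T_{n-1}$ steps and have derivative at most $6M_n$. By Kac's formula, $\chi_\mu\leq\log(6M_n)/T_{n-1}$, which tends to $0$. Thus $\chi_\mu=0$, and the remark after Lemma \ref{lem:spread} finishes the proof.
\eprf

\noindent\emph{Proof of Proposition \ref{prop:two}:}
The point $q$ lies neither in $A$ nor in the closure of any landing domain of $U_1$. So there is such a landing domain $V$, near $q$, whose closure lies in an open interval $\hat V\subset I\setminus A$. The endpoints of $V$ never return to $\ol V$, since those of $U_1$ never return to $\ol{U_1}$.

As $A$ contains the critical orbit, every component of $f^{-j}(\hat V)$ is mapped diffeomorphically onto $\hat V$, and it misses $A$. Hence the first return map $R$ to $V$ has full branches $f^{\tau_W}:W\to V$, whose domains are dense in $V$. Denote their inverses by $g_W$. All compositions of the $g_W$ have uniformly bounded distortion. Consequently, $n$-fold compositions have derivative at most $C\lambda^n$ for some $\lambda<1$.

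Put $\delta(x)=\dist(x,A)$ and $\beta=1/(2N)$, with $N$ from Lemma \ref{lem:bounds}. Let $b:I\to[0,1]$ be Lipschitz, supported in $V$, and equal to $1$ at some fixed point of $R$. For a constant $B$ to be chosen, set
$$
\varphi_s=-\psi-B\delta^\beta+sb,\qquad \Phi_s=S_{\tau_W}\varphi_s\ \text{ on }W.
$$

We first show that, for $B$ large enough and every $s$,
\begin{equation}\label{eqn:moment}
\sum_W\tau_W\sup_We^{\Phi_s}<\infty.
\end{equation}
Let $x\in W$ and $\tau=\tau_W$, and let $x_W$ be the fixed point of $R$ in $W$. Lemma \ref{lem:spread}, applied to the periodic orbit of $x_W$, gives
$$
S_\tau\psi(x_W)\geq\log|Df^\tau(x_W)|\geq-\log|W|-C.
$$
The pullbacks of $\hat V$ miss $A$, so the Koebe principle gives $|f^i(W)|\leq C\delta(f^i(x))$. Therefore
$$
|S_\tau\psi(x)-S_\tau\psi(x_W)|\leq C_0\,S_\tau(\delta^\beta)(x)
$$
for some constant $C_0$. Take $B=C_0+1$. Since $f^\tau(x)\in V$, Lemma \ref{lem:bounds}(c) gives $\delta(f^{\tau-j}(x))\ge j^{-N}/C$ for $1\le j\le\tau$. Thus $S_\tau(\delta^\beta)(x)\geq\sqrt\tau/C$. Altogether $e^{\Phi_s}\leq Ce^{|s|}|W|\exp(-\sqrt{\tau_W}/C)$ on $W$, which proves (\ref{eqn:moment}).

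Consider the operator $\scrL_su=\sum_W(e^{\Phi_s}u)\circ g_W$, and put $\rho(s)=\lim_n\|\scrL_s^n1\|_\infty^{1/n}$. The maps $f^i\circ g_W$, $0\leq i<\tau_W$, are uniformly Lipschitz. Hence, for fixed $s$, we have $[e^{\Phi_s}\circ g_W]_\beta\leq C\tau_W\sup_We^{\Phi_s}$. By (\ref{eqn:moment}), $\scrL_s$ is bounded on $C^\beta(\ol V)$, and there are constants $C_n$ with
$$
[\scrL_s^nu]_\beta\leq C\lambda^{n\beta}\|\scrL_s^n1\|_\infty[u]_\beta+C_n\|u\|_\infty.
$$
By Hennion's theorem \cite{Hennion}, the essential spectral radius is at most $\lambda^\beta\rho(s)$. No eigenvalue has modulus greater than $\rho(s)$, so the spectral radius is $\rho(s)$. A positive operator whose spectral radius exceeds its essential spectral radius has a non-negative eigenfunction $u$ for that radius \cite{Nussbaum}. If $u$ vanished at a point, it would vanish on the dense set of its preimages. So $u>0$.

The function $p=e^{\Phi_s}u/(\rho(s)\,u\circ R)$ satisfies $\sum_Wp\circ g_W=1$. Let $\eta$ be a stationary measure on $\ol V$ for the Markov chain which moves from $x$ to $g_W(x)$ with probability $p(g_W(x))$. Then $\eta$ is $R$-invariant and $\eta(W)\leq C\sup_We^{\Phi_s}$. By (\ref{eqn:moment}), the return time is $\eta$-integrable.

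For any $R$-invariant probability measure $\eta'$ with integrable return time, the partition into branches is generating and has finite entropy. Rokhlin's formula and Jensen's inequality give $h_{\eta'}(R)\leq-\int\log p\,d\eta'$, with equality for $\eta'=\eta$. In particular $h_\eta(R)>0$. By the formulae of Abramov and Kac, we conclude two things.
\begin{itemize}
\item Every ergodic $f$-invariant measure $\nu'$ with $\nu'(V)>0$ satisfies
$$
h_{\nu'}+\int\varphi_s\,d\nu'\leq\nu'(V)\log\rho(s).
$$
\item The $f$-invariant probability measure $\nu_s$ obtained by spreading $\eta$ along orbits has positive entropy and satisfies this relation with equality.
\end{itemize}

Since $\varphi_0\leq-\psi$ and $\scrP(-\psi)=0$, the second point shows that $\rho(0)\leq1$. The function $\log\rho$ is Lipschitz, and it tends to infinity with $s$ because $b=1$ at a fixed point of $R$. Choose $s$ with $\rho(s)=1$ and set $\varphi=\varphi_s$. A measure $\nu'$ with $\nu'(V)=0$ has $\int b\,d\nu'=0$, so it too satisfies $h_{\nu'}+\int\varphi\,d\nu'\leq0$. Hence $\scrP(\varphi)=0$.

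Any ergodic measure on $A$ is an equilibrium state of zero entropy. Some ergodic component $\nu$ of $\nu_s$ is an equilibrium state of positive entropy. These two give $\scrP(t\varphi)\geq\max(0,(1-t)h_\nu)$ for all $t$, with equality at $t=1$. So the pressure is not differentiable there.
\eprf

Lemma \ref{lem:spread} also applies to a tower of genuine restrictive intervals. The real map is then not transitive, but the polynomial is mixing on its Julia set.

\begin{prop}\label{prop:feig}
Let $f$ be the Feigenbaum polynomial, $A=\omega(0)$ its Cantor attractor, and $0<\alpha<\HD(A)$, where $\HD$ denotes Hausdorff dimension. Then there is an $\alpha$-H\"older function $\psi:J\to\mathbb R$ with $\scrP_J(-t\psi)=0$ for all $t\geq2$. In particular, there is a phase transition.
\end{prop}
\beginpf
Let $U_n$ be the interior of the restrictive interval of period $2^n$. Just one of its landing domains meets $f(A\cap U_n)$, and the chain $W_{n,1},\ldots,W_{n,2^n}$ of that domain covers $A$. By the real bounds (\cite{dMvS}, Section VI.2), the ratios $r_n/r_{n+1}$ are bounded, the landing maps along this chain have bounded distortion, and $|W_{n,i}|\leq C\lambda^n$ for some $\lambda<1$.

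Take $\alpha<\alpha'<\HD(A)$. For large $n$ we have $\sum_i|W_{n,i}|^{\alpha'}\geq1$, and so
$$
r_{n+1}^\alpha K_n\geq C^{-1}\sum_i|W_{n,i}|^\alpha\geq C^{-1}\lambda^{-n(\alpha'-\alpha)}.
$$
Thus Lemma \ref{lem:spread} applies. The renormalisations have uniformly bounded derivative, so the invariant measure on $A$ has exponent at most $C2^{-n}$ for every $n$. Its exponent is therefore zero, and the remark after Lemma \ref{lem:spread} applies.
\eprf

We close with two questions which these arguments leave open. The exponent $\beta$ in Proposition \ref{prop:two} has not been optimised, and we do not know whether two equilibrium states can coexist for a potential of exponent exactly $1/2$. Also, Proposition \ref{prop:above} concerns the interval only. We do not know whether $1/2$ is the threshold on the Julia sets of non-renormalisable real quadratic polynomials; Proposition \ref{prop:freeze} shows that it cannot be smaller.

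\subsection*{Acknowledgements}
Besides \cite{Dobbs}, the construction owes its almost restrictive intervals to Johnson \cite{Johnson}. The $k^{-2}$ law for a bottleneck is Yoccoz's (see \cite{dFdM}). That long saddle-node cascades leave the geometry essentially unchanged is familiar from the work of Lyubich and of Hinkle \cite{Hinkle}. Freezing on an aperiodic minimal set was obtained, for non-H\"older potentials on a shift, by Bruin and Leplaideur \cite{BL}.

\end{document}
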